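\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ex}{\mathsf{E}}

\begin{document}

\title{Homotopy solvability of finite loop spaces}
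\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected finite loop space $G$, and in particular every compact connected Lie group, is homotopy solvable: the derived length of the group $[Z,G]$ is bounded independently of the space $Z$. Zabrodsky showed this for classical groups, and the stronger property of homotopy nilpotence is known to fail for Lie groups with torsion in their homology. More precisely, we show that the second derived subgroup of $[Z,G]$ is nilpotent of bounded class. If $G$ is simply connected, the same is true of the commutator subgroup exactly when the $2$-completion of $G$ has no factor $\Ex_8$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The commutativity of a connected loop space $G$ is measured by the groups $[Z,G]$ of pointed homotopy classes of maps. When $Z$ is finite-dimensional such a group is nilpotent, by a theorem of Whitehead \cite{Whitehead}, but the bound on its class depends on $Z$. One calls $G$ \emph{homotopy nilpotent} if there is a bound valid for all $Z$, and \emph{homotopy solvable} if the groups $[Z,G]$ are solvable of bounded derived length. The classical test cases are the \emph{finite loop spaces}, those which have the homotopy type of a finite complex. Among the connected ones only tori are homotopy commutative \cite{Hubbuck}.

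Zabrodsky studied both properties in \cite[\S 2.6]{Zabrodsky} and proved that $\SU(n)$, $\mathrm{Sp}(n)$ and $\SO(2n+1)$ are homotopy solvable. Hopkins \cite{Hopkins} then used the nilpotence theorem to show that a connected, finite, homotopy associative $H$-space with torsion-free homology is homotopy nilpotent, and he conjectured that the hypothesis on torsion is unnecessary. This was disproved by Rao \cite{Rao93} for $\Spin(n)$ with $n\geq 7$. In fact, by work of Yagita \cite{Yagita} and Rao \cite{Rao97}, a compact connected Lie group with torsion in its homology is never homotopy nilpotent. What remains is the question whether the weaker property established by Zabrodsky always holds. To our knowledge this has been open even for compact Lie groups. We answer it for all finite loop spaces.

\begin{introthm}\label{thm:A}
Every connected finite loop space is homotopy solvable.
\end{introthm}

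We deduce this from a more precise statement, which says that the failure of Hopkins' conjecture for these spaces is confined to the first two steps of the derived series.

\begin{introthm}\label{thm:B}
Let $G$ be a connected finite loop space. There is an integer $c$ such that, for every space $Z$, the second derived subgroup of $[Z,G]$ is nilpotent of class at most $c$.
\end{introthm}

The number two cannot be lowered. In the simply connected case a single group is responsible for this.

\begin{introthm}\label{thm:C}
Let $G$ be a simply connected finite loop space. The commutator subgroups of the groups $[Z,G]$ are nilpotent of bounded class if and only if the loop space $G^\wedge_2$ does not have $(\Ex_8)^\wedge_2$ as a direct factor.
\end{introthm}

The question of solvability also makes sense for finite homotopy associative $H$-spaces without a classifying space. We do not settle it in that generality, as our proof uses maximal tori and the classification of $p$-compact groups \cite{AGMV,AG}. The proof also gives no explicit value for $c$.

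Let us describe the method. The arguments of Rao and Yagita take place in the Pontryagin rings $K(n)_*G$. Rather than computing these, we let $[Z,G]$ act on the complex cobordism of $Z\times G/T$, where $T$ is a maximal torus. The flag manifold has only even cells, so this is an action by matrices, and it turns out to carry all the information we need.

\begin{introthm}\label{thm:D}
Let $G$ be a simply connected compact Lie group and $w$ a group word. The verbal subgroups of the groups $[Z,G]$ defined by $w$ are nilpotent of bounded class if and only if, for every prime $p$, they act unipotently on $(\MU^\wedge_p)^*(Z\times G/T)$, with a bound independent of $Z$.
\end{introthm}

The entries of our matrices are pulled back along $Z\to G\to G/T$. This is the topological form of the coaction used by Petrov--Semenov \cite{PetrovSemenov} in their study of motives of flag varieties. The main point is that, for a simply connected simple Lie group, these classes also come from a homotopy commutative loop space, namely $\SO$ or $K(\Z,3)$, and hence vanish on commutators. The only exception is one class of degree $30$ for $\Ex_8$ at the prime $2$. It defines a character of the commutator subgroup, and we show that this character is non-trivial in $K(4)$-cohomology.

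The paper is organized as follows. Section~\ref{sec:verbal} adapts Hopkins' argument to verbal subgroups. In Section~\ref{sec:flag} we study the action on the flag manifold and prove Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:sharp} completes the proofs of Theorems~\ref{thm:C} and~\ref{thm:D} and ends with some consequences for gauge groups and homogeneous spaces.

\section{Nilpotence of verbal subgroups}\label{sec:verbal}

\subsection{Preliminaries}
Spaces are pointed and have the homotopy type of CW complexes. For a connected loop space $G=\Omega BG$ we write $G(Z)=[Z,G]$. We put $[g,h]=ghg^{-1}h^{-1}$ and denote the lower central series of a group $H$ by $H=\gamma_1H\supseteq\gamma_2H\supseteq\cdots$.

A \emph{word} $w$ is an element of the free group on $r\geq1$ letters. It defines a map $w\colon G^r\to G$, and the \emph{values} of $w$ in $G(Z)$ are the classes which factor through this map. The set of values is closed under conjugation. The subgroup it generates is the \emph{verbal subgroup} $wG(Z)$. For the words
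\[ \delta_1=[x_1,x_2] \qquad\text{and}\qquad \delta_2=[[x_1,x_2],[x_3,x_4]] \]
the verbal subgroups are the first and second derived subgroups.

\begin{definition}
A word $w$ is \emph{uniformly nilpotent on $G$} if there is an integer $c$ such that $wG(Z)$ is nilpotent of class at most $c$ for all $Z$.
\end{definition}

A group generated by a set $S$ has class at most $c$ if and only if $[s_1,[s_2,\dots,[s_c,s_{c+1}]\dots]]=1$ for all $s_i\in S$. Uniform nilpotence therefore says that a certain word map $G^{r(c+1)}\to G$ is nullhomotopic. In particular it passes from $G$ to its $p$-completions and to its direct factors.

\begin{lemma}\label{lem:units}
Let $A$ be a ring and $S$ a set of units such that $(s_1-1)\cdots(s_m-1)=0$ for all $s_i\in S$. Then the same identity holds for all elements of the group $H$ generated by $S$, and $\gamma_mH=1$.
\end{lemma}
\begin{proof}
The non-unital subring $J$ generated by the elements $s-1$ satisfies $J^m=0$. Hence $1+J$ is a group containing $H$, and $[1+J,1+J^i]\subseteq 1+J^{i+1}$.
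\end{proof}

The diagonal of $Z$ and the multiplication of $G$ make $[\Sigma^\infty_+Z,\Sigma^\infty_+G]$ a ring. Stabilization is a homomorphism from $G(Z)$ to its group of units, and it sends $g$ to $1$ exactly when $\Sigma^\infty g$ is null. For a prime $p$ we put
\[ LM=(\MU\wedge M)^\wedge_p \qquad\text{and}\qquad A_G(Z)=[\Sigma^\infty_+Z,L\Sigma^\infty_+G], \]
so that $G(Z)$ also maps to the units of the ring $A_G(Z)$.

\begin{definition}
A word $w$ is \emph{$p$-unipotent on $G$} if there is an integer $m$ such that
\[ (g_1-1)\cdots(g_m-1)=0\quad\text{in }A_G(Z) \]
for all $Z$ and all $g_1,\dots,g_m\in wG(Z)$.
\end{definition}

By Lemma~\ref{lem:units} it is enough to consider values of $w$, and then there is a universal case. Put $Y=G^r$ and let $\bar w\colon\Sigma^\infty Y\to\Sigma^\infty_+G$ be the difference of $w$ and the constant map. Multiplying $m$ copies of it gives
\[ \bar w^m\colon\Sigma^\infty Y^{\wedge m}\longrightarrow\Sigma^\infty_+G. \]
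For values $g_i$ the product $(g_1-1)\cdots(g_m-1)$ factors through $\bar w^m$. If $Z=Y^m$ and $g_i=w\circ\pr_i$, it is the composite of $\bar w^m$ with the split surjection $\Sigma^\infty_+Y^m\to\Sigma^\infty Y^{\wedge m}$. Thus $w$ is $p$-unipotent if and only if $L\bar w^m$ is null for some $m$.

\begin{lemma}\label{lem:permanence}
Let $G$ and $G'$ be connected loop spaces.
\begin{enumerate}
\item If there is a loop map $G\to G'$ inducing an isomorphism on mod $p$ homology, then $w$ is $p$-unipotent on $G$ if and only if it is $p$-unipotent on $G'$.
\item If $w$ is $p$-unipotent on $G$ and on $G'$, then it is $p$-unipotent on $G\times G'$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case the maps $L\bar w^m$ for $G$ and $G'$ are equivalent. In the second, a value of $w$ is a product $gg'$ of values in $G(Z)$ and $G'(Z)$, and these two groups commute. We have $gg'-1=a+a'+aa'$ with $a=g-1$ and $a'=g'-1$. A product of $m+m'$ such elements is a sum of monomials, each having at least $m$ factors of the first kind or at least $m'$ of the second. It therefore vanishes when $m$ and $m'$ are large.
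\end{proof}

\subsection{From stable to unstable nilpotence}
The argument of this subsection follows Hopkins \cite{Hopkins}, who treats the whole group $G(Z)$.

\begin{lemma}\label{lem:cells}
Let $t\geq1$ and let $W$ be a complex whose cells, apart from the basepoint, have dimensions between $t$ and $t+k-1$. If $f_1,\dots,f_k$ are composable maps such that each $\Sigma^tf_i$ is null, then $W\wedge(f_k\circ\dots\circ f_1)$ is null.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. The $t$-skeleton $W'$ is a wedge of $t$-spheres, so $W'\wedge f_k$ is null. Hence $W\wedge f_k$ factors through the map induced by $W\to W/W'$ on its source. It follows that $W\wedge(f_k\circ\dots\circ f_1)$ factors through $(W/W')\wedge(f_{k-1}\circ\dots\circ f_1)$, which is null by induction.
\end{proof}

\begin{proposition}\label{prop:hopkins}
Let $G$ be a connected finite loop space. A word which is $p$-unipotent on $G$ for all primes $p$ is uniformly nilpotent on $G$.
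\end{proposition}
\begin{proof}
We first show that $\bar w^m$ is null for large $m$. If $m_0>\dim G$, then $\bar w^{m_0}$ is zero on rational homology, and so it has some finite order $d$. The integer $d$ then annihilates $\bar w^m$ for every $m\geq m_0$. The group $[\Sigma^\infty Y^{\wedge m},\MU\wedge\Sigma^\infty_+G]$ is finitely generated. For large $m$ the image of $\bar w^m$ in it vanishes after completion at each of the finitely many primes dividing $d$, and is therefore zero. By the nilpotence theorem \cite[Theorem 1]{DHS}, a map from a finite spectrum which is null after smashing with $\MU$ has a null smash power. After enlarging $m$ we may thus assume that $\bar w^m$ is null.

The commutator of $G$ factors through $G\wedge G$. Composing with $w\wedge G$ gives a map $\alpha\colon Y\wedge G\to G$, whose iterates $\alpha^i\colon Y^{\wedge i}\wedge G\to G$ satisfy $\alpha^{i+j}=\alpha^i\circ(Y^{\wedge i}\wedge\alpha^j)$. The pullback of $\alpha^m$ to $Z=Y^m\times G$ is
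\[ [g_1,[g_2,\dots,[g_m,x]\dots]], \]
where $g_i=w\circ\pr_i$ and $x$ is the last projection. As $wG(Z)$ is normal, this element lies in $\gamma_m wG(Z)$. It is stably null by Lemma~\ref{lem:units}, applied to the ring $[\Sigma^\infty_+Z,\Sigma^\infty_+G]$. Hence $\alpha^m$ is stably null, and since its source is finite, $\Sigma^t\alpha^m$ is null for some $t\geq1$.

Give $Y$ the structure of a finite complex with a single vertex. Then $W=Y^{\wedge t}$ satisfies the hypothesis of Lemma~\ref{lem:cells} for some $k$. The map $\alpha^{km}$ is a composite of $k$ maps of the form $Y^{\wedge im}\wedge\alpha^m$, so that
\[ \alpha^{t+km}=\alpha^t\circ(W\wedge\alpha^{km}) \]
is null. Consequently, for every space $Z$, all right-normed commutators of $t+km+1$ values of $w$ are trivial in $G(Z)$.
\end{proof}

\section{The action on the flag manifold}\label{sec:flag}

\subsection{Preliminaries}
In this section we fix a prime $p$ and write $E=\MU^\wedge_p$ and $H^*=H^*(-;\F_p)$. We call a space $B$ \emph{even} if $H^*(B)$ is of finite type and concentrated in even degrees. Its $p$-completed suspension spectrum is then built from even cells, so $E^*(B)\to H^*(B)$ is surjective. If moreover $H^*(B)$ is finite-dimensional, then $L\Sigma^\infty_+B$ is a finite free $E$-module, any homogeneous lifts of a basis of $H^*(B)$ form a basis of $E^*(B)$, and
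\[ E^*(Z\times B)\cong E^*(Z)\otimes_{E^*}E^*(B) \]
for every space $Z$.

\begin{definition}
A \emph{flag space} for a connected loop space $G$ is the homotopy fiber $F$ of a map $BT\to BG$, with $T$ a torus, such that $F$ is even and $H^*(F)$ is finite-dimensional.
\end{definition}

The basic example is the flag manifold $G/T$ of a compact connected Lie group. In general $G$ acts on $F$ with homotopy orbits $F_{hG}\simeq BT$, and we write $\pi\colon G\to F$ for the orbit map of the basepoint $x_0$. An element $g\in G(Z)$ determines a self-map
\[ \rho(g)\colon Z\times F\longrightarrow Z\times F,\qquad (z,x)\mapsto(z,g(z)x). \]
In this way $G(Z)$ acts from the right on $E^*(Z\times F)$, by $E^*(Z)$-linear maps. We say that $w$ is \emph{unipotent on $F$} if there is an integer $m$ such that
\[ (\rho(g_1)^*-1)\cdots(\rho(g_m)^*-1)=0 \]
for all $Z$ and all $g_i\in wG(Z)$. As before, it suffices to check this for $Z=Y^m$.

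\begin{proposition}\label{prop:flag}
If $w$ is unipotent on a flag space for $G$, then it is $p$-unipotent on $G$.
\end{proposition}
\begin{proof}
For a spectrum $M$ with $G$-action, multiplication by $\bar w^m$ is a natural map $\theta^m_M\colon Y^{\wedge m}\wedge M\to M$. Let $\mathcal C$ be the class of those $M$ for which some $L\theta^m_M$ is null. It is closed under shifts, and also under extensions. Indeed, let $M'\to M\to M''$ be a cofiber sequence with $L\theta^a_{M'}$ and $L\theta^b_{M''}$ null. Then $L\theta^b_M$ lifts to $LM'$, so $L\theta^{a+b}_M$ factors through $L\theta^a_{M'}$. We have to show that $\mathcal C$ contains $\Sigma^\infty_+G$ with the translation action.

Let $V$ be a complex vector bundle on $BT$ and $F^V$ the Thom spectrum of its pullback to $F$, with the induced $G$-action. Its Thom class comes from $BT=F_{hG}$ and is thus invariant. Under the Thom isomorphism, the effect of $\theta^m_{F^V}$ on $E$-cohomology is therefore given by the product of the operators $\rho(w\circ\pr_i)^*-1$ for $Z=Y^m$. This is zero for large $m$. As $LF^V$ is a finite free $E$-module, $F^V$ belongs to $\mathcal C$.

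Choose an isomorphism $T\cong(S^1)^\ell$ and let $V_1,\dots,V_\ell$ be the corresponding line bundles on $BT$. The fiber product of their circle bundles over $BT$ is contractible, so its pullback to $F$ is the $G$-space $G$. Smashing together the fiberwise cofiber sequences $S(V_i)_+\to S^0\to S^{V_i}$ exhibits $\Sigma^\infty_+G$ as the total fiber of an $\ell$-cube of spectra with $G$-action whose vertices are of the form $F^V$. Hence it belongs to $\mathcal C$.
\end{proof}

\subsection{Matrix coefficients}
For $g\in G(Z)$ we abbreviate the ring homomorphism $(\pi\circ g)^*\colon E^*(F)\to E^*(Z)$ to $g^\sharp$. Fix a homogeneous basis $b_1,\dots,b_s$ of $E^*(F)$. The following lemma is a topological counterpart of the construction of the coaction in \cite{PetrovSemenov}.

\begin{lemma}\label{lem:matrix}
For every $y\in E^*(F)$ there are classes $f_1,\dots,f_s\in E^*(F)$ such that
\[ \rho(g)^*(1\otimes y)=\sum_j g^\sharp(f_j)\otimes b_j \qquad\text{and}\qquad (gh)^\sharp(y)=\sum_j g^\sharp(f_j)\,h^\sharp(b_j) \]
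for all $Z$ and all $g,h\in G(Z)$. In particular $\rho(g)^*$ is determined by $g^\sharp$.
\end{lemma}
\begin{proof}
Let $Q=(F\times F)_{hG}$. The first projection induces a fibration $Q\to BT$ with fiber $x_0\times F$. Base and fiber are even, so $Q$ is even and $E^*(Q)\to E^*(F)$ is surjective. Lift $b_j$ to $Q$ and pull the lift back to a class $\tilde b_j\in E^*(F\times F)$. By the Leray--Hirsch theorem these classes form a basis over $\pr_1^*E^*(F)$, and we may write
\[ \pr_2^*y=\sum_j\pr_1^*(f_j)\,\tilde b_j. \]
Now pull back along the map $G\times F\to F\times F$ given by $(k,x)\mapsto(kx_0,kx)$. Its composite with the map to $Q$ is homotopic to $(k,x)\mapsto[x_0,x]$, so $\tilde b_j$ becomes $1\otimes b_j$. Thus the action map $G\times F\to F$ pulls $y$ back to $\sum_j\pi^*f_j\otimes b_j$, which gives the first formula. The second follows by restricting along the graph of $\pi\circ h$.
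\end{proof}

Suppose now that we are given a homotopy commutative square
\begin{equation}\label{eq:square}
\begin{tikzcd}
G \ar[r,"\varphi"] \ar[d,"\pi"'] & A \ar[d]\\
F \ar[r] & B
\end{tikzcd}
\end{equation}
in which $\varphi$ is a loop map to a homotopy commutative loop space, and $B$ is connected and even. Let $N(Z)$ be the kernel of $G(Z)\to[Z,A]$. It contains the commutator subgroup of $G(Z)$. Let $\bar C\subseteq H^*(F)$ be the subalgebra generated by the images of $H^*(BT)$ and $H^*(B)$.

\begin{proposition}\label{prop:square}
In this situation the following hold.
\begin{enumerate}
\item If $H^*(F)=\bar C$, then $N(Z)$ acts trivially on $E^*(Z\times F)$.
\item Suppose that $H^*(F)=\bar C+\bar C\bar e$ for a class $\bar e$ of degree $d>0$. Choose a lift $e\in\tilde E^d(F)$ and put $u(g)=g^\sharp(e)$. Then there is an element $\kappa\in E^{-d}$ such that
\begin{equation}\label{eq:law}
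u(gh)=u(g)+u(h)+\kappa\,u(g)u(h)
\end{equation}
for all $Z$ and all $g,h\in N(Z)$. Moreover, the commutator subgroup of $N(Z)$ acts trivially on $E^*(Z\times F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $C\subseteq E^*(F)$ be the $E^*$-subalgebra generated by the images of $E^*(BT)$ and $E^*(B)$. It surjects onto $\bar C$. If $g\in N(Z)$, then $\pi\circ g$ becomes null in both $BT$ and $B$. Hence $g^\sharp$ agrees with $1^\sharp$ on $C$, and $1^\sharp$ is the restriction $E^*(F)\to E^*$ to the basepoint followed by the unit of $E^*(Z)$. In the first case $C=E^*(F)$, so the claim follows from Lemma~\ref{lem:matrix}.

In the second case $E^*(F)=C+Ce$, so for $g\in N(Z)$ the homomorphism $g^\sharp$ is determined by $u(g)$. Apply Lemma~\ref{lem:matrix} to $y=e$ and write each $f_j$ and $b_j$ as an element of $C+Ce$. We obtain constants $\kappa_0,\kappa_1,\kappa_2,\kappa\in E^*$ with
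\[ u(gh)=\kappa_0+\kappa_1u(g)+\kappa_2u(h)+\kappa\,u(g)u(h) \]
for all $g,h\in N(Z)$. Since $u(1)=0$, substituting $1$ for one or both variables shows that $\kappa_0=0$, $\kappa_1u(g)=u(g)$ and $\kappa_2u(h)=u(h)$. This proves \eqref{eq:law}. The right-hand side of \eqref{eq:law} is symmetric, so $(gh)^\sharp=(hg)^\sharp$, and Lemma~\ref{lem:matrix} gives $\rho(gh)^*=\rho(hg)^*$.
\end{proof}

\subsection{The simple groups}\label{subsec:simple}
Let $G$ be a simply connected simple compact Lie group and $F=G/T$. We recall from Kac \cite{Kac} that the kernel of $\pi^*\colon H^*(F)\to H^*(G)$ is the ideal generated by the image of $H^2(BT)$. The image of $\pi^*$ is $\F_p$, except for the groups $\Spin(n)$ at $p=2$ and in the cases below. Here the $x_i$ are the standard generators of $H^*(G)$, see \cite{MimuraToda,Mimura}.
\[
\begin{array}{l|c|l}
G & p & \text{image of }\pi^*\\ \hline
\mathsf G_2,\ \mathsf F_4,\ \Ex_6 & 2 & \F_2[x_3^2]/(x_3^4)\\
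\Ex_7 & 2 & \F_2[x_3^2,x_5^2,x_9^2]/(x_3^4,x_5^4,x_9^4)\\
\Ex_8 & 2 & \F_2[x_3^2,x_5^2,x_9^2,x_{15}^2]/(x_3^{16},x_5^8,x_9^4,x_{15}^4)\\
\mathsf F_4,\ \Ex_6,\ \Ex_7 & 3 & \F_3[x_8]/(x_8^3)\\
\Ex_8 & 3 & \F_3[x_8,x_{20}]/(x_8^3,x_{20}^3)\\
\Ex_8 & 5 & \F_5[x_{12}]/(x_{12}^5)
\end{array}
\]
The class $x_3$ is the reduction of a generator of $H^3(G;\Z)$. At $p=2$ one has $x_5=\Sq^2x_3$ and $x_9=\Sq^4x_5$. At odd primes one has $x_{2p+2}=\beta P^1x_3$, and $x_{20}=P^3x_8$ for $\Ex_8$ at $p=3$.

\begin{theorem}\label{thm:simple}
Let $G$ be a simply connected simple compact Lie group. If $(G,p)\neq(\Ex_8,2)$, then the commutator subgroup of $G(Z)$ acts trivially on $E^*(Z\times F)$ for every $Z$. In the remaining case the second derived subgroup acts trivially.
\end{theorem}
\begin{proof}
If the image of $\pi^*$ is $\F_p$, we apply Proposition~\ref{prop:square}(1) with $A=B=\ast$.

For $G=\Spin(n)$ we take $A=\SO$ and $B=\SO/\U$. With $k=\lfloor n/2\rfloor$, the map $F\to B$ is the composite
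\[ F\longrightarrow\SO(n)/\U(k)\longrightarrow\SO/\U. \]
The second map is the inclusion of a Schubert variety into a complex with even cells, and so it is surjective on cohomology. The first is a bundle whose fiber is the flag manifold of $\U(k)$, and the cohomology of this fiber is generated by the image of $H^*(BT)$. Thus $H^*(F)=\bar C$ by the Leray--Hirsch theorem, and Proposition~\ref{prop:square}(1) applies again.

For the cases in the table, let $\underline{\ell}_i=\Omega^\infty\Sigma^i\BP\langle1\rangle$. There is a fiber sequence
\[ K(\Z_{(p)},3)\longrightarrow\underline\ell_{2p+2}\xrightarrow{\,v_1\,}\underline\ell_4\longrightarrow K(\Z_{(p)},4), \]
whose first map pulls the mod $p$ fundamental class back to a unit multiple of $Q_1\iota_3$. By a theorem of Wilson \cite{Wilson} the space $\underline\ell_{2p+2}$ is even. (This source of cobordism classes on Eilenberg--Mac Lane spaces is familiar from \cite{Tamanoi}.) Let $BG\to K(\Z_{(p)},4)$ represent a generator. As $BT$ is even, the restriction of this map to $BT$ lifts to $\underline\ell_4$. Passing to fibers gives a square \eqref{eq:square} with $A=K(\Z_{(p)},3)$ and $B=\underline\ell_{2p+2}$, in which $\varphi$ represents $x_3$.

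The algebra $\pi^*\bar C$ is closed under Steenrod operations and contains $Q_1x_3$. The latter is $\pm x_{2p+2}$ for odd $p$ and $x_3^2$ for $p=2$. Since $x_5^2=\Sq^4x_3^2$ and $x_9^2=\Sq^8x_5^2$, we see that $\pi^*\bar C$ contains all generators in the table with the possible exception of $x_{15}^2$. The kernel of $\pi^*$ is generated by elements of $\bar C$ of positive degree. It follows that $H^*(F)=\bar C$ unless $(G,p)=(\Ex_8,2)$, in which case $H^*(F)=\bar C+\bar C\bar e$ for any $\bar e$ of degree $30$ with $\pi^*\bar e=x_{15}^2$. The two parts of Proposition~\ref{prop:square} now give the two assertions.
\end{proof}

The $p$-completion of a connected finite loop space is a connected $p$-compact group in the sense of Dwyer--Wilkerson \cite{DW94}. By the classification \cite[Theorem 1.2]{AGMV}, \cite[Theorem 1.1]{AG} (see also \cite{Moller}), every connected $p$-compact group is a product of the $p$-completion of a compact connected Lie group and finitely many \emph{exotic} groups. For odd $p$ an exotic group $X$ has torsion-free $\Z_p$-cohomology, so $H^*(BX)$ is polynomial on generators of even degree, whose number is the rank of $X$. For $p=2$ the only exotic group is the group $\DI(4)$ of \cite{DW93}. It has rank $3$, and $H^*(B\DI(4))=\F_2[c_8,c_{12},c_{14},c_{15}]$.

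\begin{lemma}\label{lem:exotic}
The word $\delta_1$ is $p$-unipotent on every exotic $p$-compact group $X$.
\end{lemma}
\begin{proof}
Let $BT\to BX$ be the composite of $BT\to BT^\wedge_p$ with a maximal torus, and let $F$ be its fiber. By \cite{DW94} the algebra $H^*(BT)$ is a finite module over $H^*(BX)$. For odd $p$ the generators of $H^*(BX)$ therefore map to a regular sequence, and the Eilenberg--Moore spectral sequence identifies $H^*(F)$ with the quotient of $H^*(BT)$ by this sequence.

For $\DI(4)$ the class $c_{15}$ maps to zero, so the images of the other three generators form a regular sequence. The $E_2$-term of the spectral sequence is
\[ H^*(BT)/(c_8,c_{12},c_{14})\otimes\Lambda(\bar e),\qquad|\bar e|=14. \]
It is concentrated in even total degrees, so there are no differentials.

In both cases $F$ is a flag space to which Proposition~\ref{prop:square} applies with $A=B=\ast$, and hence with $N(Z)=X(Z)$. Thus commutators act trivially, and we conclude by Proposition~\ref{prop:flag}.
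\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Theorem~\ref{thm:A} follows from Theorem~\ref{thm:B}, and by Proposition~\ref{prop:hopkins} it suffices to show that $\delta_2$ is $p$-unipotent on $G$ for every $p$. Note that $\delta_2$ is $p$-unipotent whenever $\delta_1$ is. By the classification and Lemmas~\ref{lem:permanence} and~\ref{lem:exotic}, we may assume that $G$ is a compact connected Lie group.

The simply connected group $\Ex_8$ has trivial center. Therefore $G\cong K\times(\Ex_8)^k$, where $K$ has no simple factor of that type. On $\Ex_8$ the word $\delta_2$ is $p$-unipotent by Theorem~\ref{thm:simple} and Proposition~\ref{prop:flag}, so it remains to treat $K$.

Let $\tilde K$ be the universal cover of the commutator subgroup of $K$. The same two results and Lemma~\ref{lem:permanence} show that $\delta_1$ is $p$-unipotent on $\tilde K$. The commutator map $K\times K\to K$ lifts to $\tilde K$. Hence $\delta_1K(Z)$ lies in the image of $\tilde K(Z)$, and $\delta_2K(Z)$ lies in the image of $\delta_1\tilde K(Z)$. Applying the ring homomorphism $A_{\tilde K}(Z)\to A_K(Z)$ finishes the proof.
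\end{proof}

\section{The exceptional behaviour of $\Ex_8$}\label{sec:sharp}

In this section we show that the exception in Theorem~\ref{thm:simple} is visible in the groups $G(Z)$ themselves. We begin with a converse to the results above.

\subsection{The conjugation action on based loops}
Let $G$ be a simply connected compact Lie group, acting on $\Omega G$ by conjugation. We use the following facts from \cite[Chapter 8]{PressleySegal}. The inclusion of the polynomial loops into $\Omega G$ is an equivalence. The space of polynomial loops is a complex with even cells, and it is a union of $G$-invariant strata whose closures, the Schubert varieties, are finite subcomplexes containing the constant loop. The stratum of a regular homomorphism $S^1\to T$ is the total space of a $G$-equivariant complex vector bundle over $F=G/T$. Let $S$ be the closure of such a stratum and $S'$ the complement of the stratum in $S$. Then $E^*(\Omega G)\to E^*(S)$ is surjective, and $S/S'$ is the Thom space of this bundle.

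\begin{proposition}\label{prop:converse}
If $w$ is uniformly nilpotent on $G^\wedge_p$, then it is unipotent on $F$ at the prime $p$.
\end{proposition}
\begin{proof}
We may assume that $Z$ is finite. For $g\in G(Z)$ let $\sigma_g$ be the self-map $(z,s)\mapsto(z,g(z)sg(z)^{-1})$ of $Z\times S$. Let $\lambda_g$ be its second component, regarded as an element of the abelian group $[Z_+\wedge S,\Omega G]$. This group is the kernel of the restriction $G(Z\times\Sigma S)\to G(Z)$, and conjugation by $g$ takes $\lambda_h$ to $\lambda_{gh}$. In additive notation we have $[g,\lambda]=(g-1)\lambda$. The hypothesis thus provides an integer $m$, independent of $Z$, such that
\[ \xi=(g_1-1)\cdots(g_m-1)\lambda_1 \]
becomes null in $\Omega(G^\wedge_p)$ whenever $g_1,\dots,g_m\in wG(Z)$. In particular $\xi$ is zero on reduced $E$-cohomology.

Consider the ideal $I=E^*(Z)\otimes_{E^*}\tilde E^*(S)$ of $E^*(Z\times S)$. It satisfies $I^{\dim S+1}=0$. For $a\in\tilde E^*(\Omega G)$ the assignment $\lambda\mapsto\lambda^*a$ is additive modulo $I^2$, because the reduced coproduct of $a$ is a finite sum of products of reduced classes on the square of any finite subcomplex. Hence, modulo $I^2$,
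\[ (\sigma_{g_m}^*-1)\cdots(\sigma_{g_1}^*-1)(1\otimes a|_S)\equiv\xi^*a=0. \]
The classes $1\otimes a|_S$ generate $I$ over $E^*(Z)$. So if $J$ denotes the augmentation ideal of the group ring of $wG(Z)$, then $J^m$ annihilates $I/I^2$. As $I^k/I^{k+1}$ is a quotient of the $k$-th tensor power of $I/I^2$, it is annihilated by $J^{km}$. Therefore $I$ is annihilated by a power of $J$ that does not depend on $Z$.

Finally, $I$ contains $E^*(Z)\otimes_{E^*}\tilde E^*(S/S')$ as a submodule, since all cells are even. The Thom class of an equivariant bundle is invariant, so this submodule is equivariantly isomorphic to a shift of $E^*(Z\times F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
One implication follows from Propositions~\ref{prop:flag} and~\ref{prop:hopkins}. The other is Proposition~\ref{prop:converse}, as uniform nilpotence passes to $p$-completions.
\end{proof}

\subsection{A character of the commutator subgroup}
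Let now $G=\Ex_8$ and $p=2$. As in the proof of Theorem~\ref{thm:simple}, let $N(Z)$ be the kernel of $G(Z)\to H^3(Z;\Z_{(2)})$, and let $e\in\tilde E^{30}(F)$ be a class such that $\pi^*e$ reduces to $x_{15}^2$. Proposition~\ref{prop:square} supplies an element $\kappa\in\pi_{30}E$, and \eqref{eq:law} implies that $g\mapsto1+\kappa u(g)$ is a character of $N(Z)$. We will study its image under the ring maps
\[ E\longrightarrow k(4)\longrightarrow K(4) \]
to connective and periodic Morava $K$-theory. Recall that $\pi_*k(4)=\F_2[v_4]$ with $|v_4|=30$.

\begin{lemma}\label{lem:commutator}
The image of $u(\delta_1)$ in $K(4)^{30}(G\times G)$ is non-zero.
\end{lemma}
\begin{proof}
The mod $2$ reduction of this class is $\delta_1^*(x_{15}^2)$. The generators $x_3,x_5,x_9$ are primitive and hence are annihilated by $\delta_1^*$. By \cite{IKT}, see also \cite{Mimura}, the reduced coproduct of $x_{15}$ is $x_3^4\otimes x_3+x_5^2\otimes x_5+x_3^2\otimes x_9$. That of $x_{15}^2$ is therefore
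\[ \psi=x_3^8\otimes x_3^2+x_5^4\otimes x_5^2+x_3^4\otimes x_9^2. \]
Evaluating both sides of the identity $gh=[g,h]\,hg$ on $x_{15}^2$ gives $\delta_1^*(x_{15}^2)=\psi+\tau\psi$, where $\tau$ exchanges the factors. This is non-zero. Differentials in the Atiyah--Hirzebruch spectral sequence for $K(4)$ have length at least $31$, so none of them can hit a class in $H^{30}$.
\end{proof}

\begin{lemma}\label{lem:kappa}
The image of $\kappa$ in $\pi_{30}k(4)$ is $v_4$.
\end{lemma}
\begin{proof}
Let $j\colon X\to G$ be the $3$-connected cover, a loop map, and let $\mu$ be the multiplication of $X$. By \cite{Kachi}, see also \cite{Mimura}, we have
\[ H^*(X)=\F_2[y_{15},y_{32}]/(y_{15}^4)\otimes\Lambda(y_{23},y_{27},y_{29},y_{33},y_{35},y_{39},y_{47}), \]
with $y_{15}=j^*x_{15}$. Put $y=y_{15}$, and write $\bar\mu^*=\mu^*-\pr_1^*-\pr_2^*$. We need three consequences of this description.
\begin{enumerate}
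\item[(a)] The group $H^{46}(X)$ vanishes, so that $Q_4y=0$.
\item[(b)] We have $Q_3y=y^2$. Indeed, $Q_3$ is the sum of $\Sq^{15}$ and admissible monomials of length at least two. The latter end in some $\Sq^i$ with $1\leq i\leq5$, which annihilates $y$ for degree reasons.
\item[(c)] The group $H^{60}(X)$ is spanned by $y_{27}y_{33}$. Both factors are primitive for degree reasons, so no element of $\bar\mu^*H^{60}(X)$ has a component in $H^{30}(X)\otimes H^{30}(X)$.
\end{enumerate}

We work with the ring spectrum $k=\tau_{\leq30}k(4)$, for which there are exact sequences
\[ H^{i-1}\xrightarrow{\,Q_4\,}H^{i+30}\xrightarrow{\,v\,}k^i\longrightarrow H^i\xrightarrow{\,Q_4\,}H^{i+31}. \]
The image of $v$ is an ideal of square zero. At the prime $2$ the product on $k(4)$ satisfies $ab+ba=v_4\,Q_3(a)Q_3(b)$, where $Q_3$ lifts the Milnor operation of the same name \cite{Wurgler,Strickland}. In $k$-cohomology this becomes
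\[ ab+ba=v(Q_3\bar a\cdot Q_3\bar b), \]
with bars denoting reduction to mod $2$ cohomology.

By (a) we can lift $y$ to a class $x\in k^{15}(X)$. As $y$ is primitive, we have $\mu^*x=\pr_1^*x+\pr_2^*x+v(t)$ for some $t$. Upon squaring, the terms involving $t$ cancel, and (b) gives
\[ \bar\mu^*(x^2)=v(y^2\otimes y^2). \]
Let $u\in k^{30}(X)$ be the image of $u(j)$. It reduces to $y^2$, so $u=x^2+v(z)$ for some $z\in H^{60}(X)$. Thus $\bar\mu^*u=v(y^2\otimes y^2+\bar\mu^*z)$.

On the other hand, write the image of $\kappa$ as $\varepsilon v_4$ with $\varepsilon\in\F_2$. The classes $j\circ\pr_1$ and $j\circ\pr_2$ lie in $N(X\times X)$, so \eqref{eq:law} gives $\bar\mu^*u=v(\varepsilon\,y^2\otimes y^2)$. Comparing the two expressions, we find that
\[ (1+\varepsilon)\,y^2\otimes y^2+\bar\mu^*z\ \in\ Q_4H^{29}(X\times X). \]
Since $X$ is $14$-connected, the group on the right is contained in $H^{60}(X)\otimes1+1\otimes H^{60}(X)$. By (c) we conclude that $(1+\varepsilon)\,y^2\otimes y^2=0$, and so $\varepsilon=1$.
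\end{proof}

\begin{proposition}\label{prop:E8}
The word $\delta_1$ is not uniformly nilpotent on $(\Ex_8)^\wedge_2$.
\end{proposition}
\begin{proof}
Let $m\geq1$ and $Z=(G\times G)^m$, and put $g_i=\delta_1\circ\pr_i\in N(Z)$. Apply the product of the operators $\rho(g_i)^*-1$ to $1\otimes e$ and restrict to $Z\times x_0$. By \eqref{eq:law} and inclusion--exclusion, the result is
\[ \sum_{P\subseteq\{1,\dots,m\}}(-1)^{m-|P|}\,u\Bigl(\prod_{i\in P}g_i\Bigr)=\kappa^{m-1}u(g_1)\cdots u(g_m). \]
By Lemma~\ref{lem:kappa} its image in $K(4)^*(Z)$ is $v_4^{m-1}$ times the $m$-fold external power of $u(\delta_1)$. This is non-zero by Lemma~\ref{lem:commutator} and the K\"unneth theorem. Hence $\delta_1$ is not unipotent on $F$, and Proposition~\ref{prop:converse} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $G$ be a simply connected finite loop space. If $\delta_1$ is uniformly nilpotent on $G$, then it is so on every direct factor of $G^\wedge_2$. By Proposition~\ref{prop:E8}, none of these is $(\Ex_8)^\wedge_2$.

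Conversely, suppose that there is no such factor. For a prime $p$, write $G^\wedge_p$ as the product of exotic groups and the completion of a compact connected Lie group $K$. The group $\pi_1K$ is finite of order prime to $p$, so we may replace $K$ by its universal cover. Then $K$ is a product of simply connected simple groups, none of which is $\Ex_8$ if $p=2$. Theorem~\ref{thm:simple}, Proposition~\ref{prop:flag} and Lemmas~\ref{lem:permanence} and~\ref{lem:exotic} show that $\delta_1$ is $p$-unipotent on $G$. We conclude by Proposition~\ref{prop:hopkins}.
\end{proof}

\subsection{Gauge groups and homogeneous spaces}
Unlike homotopy nilpotence, homotopy solvability is preserved by extensions, because a fiber sequence of loop spaces and loop maps induces exact sequences of groups of homotopy classes. Theorem~\ref{thm:A} therefore has consequences for loop spaces which are not connected or not finite.

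\begin{corollary}
Let $G$ be a compact Lie group.
\begin{enumerate}
\item The group $G$ is homotopy solvable if and only if $\pi_0G$ is solvable.
\item If $\pi_0G$ is solvable, then the gauge group of any principal $G$-bundle over a finite complex is homotopy solvable.
\item If $H\subseteq G$ is a closed subgroup with $\pi_0H$ solvable, then $\Omega(G/H)$ is homotopy solvable.
\end{enumerate}
\end{corollary}
\begin{proof}
The group $G$ is an extension of $\pi_0G=[S^0,G]$ by its identity component, which gives (1). For (2) we restrict gauge transformations to the skeleta of the base. This yields a finite tower of fibrations of topological groups which starts with a finite power of $G$, and whose fibers are products of the homotopy commutative groups $\Omega^iG$ with $i\geq1$. Part (3) follows from (1) and the fiber sequence $\Omega G\to\Omega(G/H)\to H$.
\end{proof}

\end{document}
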